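\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}
\title{A short proof of the trisecant theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short proof of Krichever's theorem, conjectured by Welters, that a single trisecant of the Kummer variety characterizes Jacobians among indecomposable principally polarized abelian varieties. All three types of trisecants are covered. The new ingredient is an orthogonality relation between the components of the intersection of two theta-divisors. It follows from the evenness of second order theta-functions.
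\end{abstract}

\section{Introduction}

By Fay's identity \cite{fay}, the Kummer variety of a Jacobian has many trisecant lines. Gunning \cite{gun} and Welters \cite{wel} showed that a suitable one-parameter family of such lines exists only for Jacobians. Guided by Novikov's conjecture on the KP equation, soon afterwards a theorem of Shiota \cite{shiota}, Welters asked whether one line is already enough. The positive answer is due to Krichever \cite{kr1,kr2}. Our purpose is to derive it from the Gunning--Welters criterion and textbook facts on abelian varieties.

Throughout, $X=\CC^g/\Lambda$, $\Lambda=\ZZ^g+B\ZZ^g$, is an indecomposable principally polarized abelian variety, $\theta(z)=\theta(z|B)$ is its Riemann theta-function, and $\Theta=\{\theta=0\}$. We leave aside the trivial case $g=1$. For a function $f$ we write $f_a(z)=f(z+a)$, and we put $\Theta_a=\{\theta_a=0\}$. The derivative along a vector $V$ is denoted by $\p_V$.

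Let $K(z)\in\CC^{2^g}$ be the vector with coordinates $\theta[\alpha,0](2z|2B)$, $\alpha\in\frac12\ZZ^g/\ZZ^g$. These functions are even, form a basis of $H^0(X,\OO(2\Theta))$, and satisfy the addition formula
\begin{equation}\label{add}
\theta(z+a)\,\theta(z-a)=K(z)\cdot K(a).
\end{equation}
The Kummer variety is the image of the induced map $X\to\mathbb P^{2^g-1}$. A \emph{trisecant} is a linear relation of one of the following types:
\begin{itemize}
\item[(i)] $(\p_V^2+\p_W+c)K(a)=0$, where $V\ne0$ and $2a\notin\Lambda$ (a flex);
\item[(ii)] a nontrivial relation between $\p_VK(a)$, $K(a)$, $K(b)$, where $V\neq0$ and $2a,\,a\pm b\notin\Lambda$;
\item[(iii)] a nontrivial relation between $K(a_1)$, $K(a_2)$, $K(a_3)$, where $a_i\pm a_j\notin\Lambda$ for $i\ne j$.
\end{itemize}

\begin{theo}\label{main}
$X$ is the Jacobian of a smooth curve if and only if its Kummer variety has a trisecant of one of the types {\rm (i), (ii), (iii)}.
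\end{theo}

We also prove the finer statements from \cite{kr2}. The first of them concerns type (ii). Its condition $(C)$ is implied by a flex as well, so it settles type (i) at the same time.

\begin{theo}\label{semi}
Let $U\notin\Lambda$ and $V\neq0$. The following conditions are equivalent, and $X$ is a Jacobian if and only if they hold for some such $U,V$.

$(A)$ There are $A\not\equiv0,U \pmod\Lambda$ and $p,q\in\CC$ such that for every $z$ the functions
\[
\tau(m,t)=\theta(mU+tV+z),\qquad
\psi(m,t)=\frac{\theta(A+mU+tV+z)}{\tau(m,t)}\,e^{mp+tq}
\]
satisfy
\begin{equation}\label{lax}
\p_t\psi(m,t)=\psi(m+1,t)+\Bigl(\p_t\ln\frac{\tau(m+1,t)}{\tau(m,t)}\Bigr)\psi(m,t).
\end{equation}

$(B)$ There are $A\not\equiv0,U\pmod\Lambda$ and $p,q\in\CC$ such that
\begin{equation}\label{B}
(\p_VK)\Bigl(\frac{A-U}2\Bigr)+qK\Bigl(\frac{A-U}2\Bigr)=e^pK\Bigl(\frac{A+U}2\Bigr).
\end{equation}

$(C)$ On $\Theta$ one has
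\begin{equation}\label{C}
\p_V(\theta_U\theta_{-U})\,\p_V\theta=\theta_U\theta_{-U}\,\p_V^2\theta .
\end{equation}
\end{theo}

The second statement concerns type (iii).

\begin{theo}\label{disc}
Let $U,V,U-V\notin\Lambda$. Conditions $(A)$ and $(B)$ below are equivalent, and $X$ is a Jacobian if and only if they hold for some such $U,V$. They imply $(C)$. Conversely, $(C)$ implies them, provided that the subgroup of $X$ generated by $U$ and $V$ is not isomorphic to $(\ZZ/N)^2$ for any $N\ge2$.

$(A)$ There are $A\not\equiv0,U,V\pmod\Lambda$ and $p,q\in\CC$ such that for every $z$ the functions
\[
\tau(m,n)=\theta(mU+nV+z),\qquad
\psi(m,n)=\frac{\theta(A+mU+nV+z)}{\tau(m,n)}\,e^{mp+nq}
\]
satisfy
\begin{equation}\label{laxd}
\psi(m,n+1)=\psi(m+1,n)+\frac{\tau(m+1,n+1)\,\tau(m,n)}{\tau(m,n+1)\,\tau(m+1,n)}\,\psi(m,n).
\end{equation}

$(B)$ There are $A\not\equiv0,U,V\pmod\Lambda$ and $p,q\in\CC$ such that
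\begin{equation}\label{Bd}
K\Bigl(\frac{A-U-V}2\Bigr)+e^pK\Bigl(\frac{A+U-V}2\Bigr)=e^qK\Bigl(\frac{A-U+V}2\Bigr).
\end{equation}

$(C)$ On $\Theta$ one has
\begin{equation}\label{Cd}
\theta_U\,\theta_{-V}\,\theta_{V-U}+\theta_{-U}\,\theta_V\,\theta_{U-V}=0 .
\end{equation}
\end{theo}

The proviso on $(C)$ is absent from \cite[Theorem 1.2]{kr2}, but \emph{without a proviso the statement is false}. Let $e_1$ be the first basis vector, $U=e_1/2$ and $V=Be_1/2$. The quasi-periodicity of $\theta$ gives
\[
\theta_{-U}=\theta_U,\qquad \theta_V=e^{-2\pi iz_1}\theta_{-V},\qquad
\theta_{V-U}=-e^{-2\pi iz_1}\theta_{U-V}.
\]
So (\ref{Cd}) holds identically on every $X$, Jacobian or not, and $N=2$ has to be excluded. We do not decide whether $(C)$ alone suffices when $N\geq3$. Theorem \ref{main} and conditions $(A)$, $(B)$ need no proviso, because for them our proof uses the trisecant itself and not only its consequence (\ref{Cd}).

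The ``only if'' parts of the three theorems are Fay's identity and its limiting forms \cite{fay}. For the ``if'' parts we use the following result.

\medskip\noindent
{\bf The Gunning--Welters criterion} \cite[Theorem 0.5]{wel}. {\it Let $a_1,a_2,a_3$ be distinct points of $X$. If the set of $\zeta\in X$ for which $K(\zeta+a_1)$, $K(\zeta+a_2)$, $K(\zeta+a_3)$ are linearly dependent has positive dimension, then $X$ is the Jacobian of a smooth curve.}
\medskip

The plan of extending one relation, order by order, to a formal family of trisecants goes back to Arbarello and De Concini \cite{ad1,ad2} and to Debarre \cite{deb}. Its known difficulty is that $\Theta$ may contain subvarieties of codimension two in $X$ which are invariant under the relevant translations. In \cite{deb,akm} they are excluded by additional hypotheses. Krichever constructs wave functions away from them, and then passes through commuting operators, their possibly singular spectral curves, and the KP flows. Arbarello, Codogni and Pareschi \cite{acp} treat types (i) and (ii) using the generic reducedness of base loci in codimension two. That fact was recently proved by Huang and Jiang \cite{hj} and by Meng and Popa \cite{mp}, by means of Hodge ideals, generic vanishing and a classification theorem of Chen \cite{chen}.

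We replace these tools by one computation with a Koszul complex. The scheme $Y=\Theta_a\cap\Theta_b$ has an involution $\iota$. In Section 2 we show that different $\iota$-orbits of components of $Y$ define mutually orthogonal subspaces of the space of holomorphic $(g-2)$-forms on $X$. It follows that the multiplicity of a component is determined, up to a factor of two, by its cohomology class. In Section 3 this gives the inequality between multiplicities which is needed on the invariant components, and in Section 4 the formal family is constructed. In Section 5 the same orthogonality reduces type (iii) to type (ii).

Several ingredients are borrowed. The conditions $(C)$, and the reading of (\ref{C}) as an equation for the zeros of $\tau$, are Krichever's. The induction of Section 4 follows the pattern of \cite[\S\S3, 5]{deb}, where relation (\ref{R}) appears for the KP equation. The idea of obtaining a tangent trisecant from a regular quotient of theta-functions is taken from \cite[\S4]{deb}. Nondegeneracy of cycles is Ran's notion \cite{ran}, and the Koszul complex of $Y$ was applied to trisecants by Beauville and Debarre \cite{bd}. For smooth $Y$, the eigenspace computation which opens the proof of Lemma \ref{key} is classical when $g=3$, where $X$ is the Prym variety of $Y\to Y/\iota$; for $g=4$ see Kr\"amer \cite{kra}. Evenness is exploited in a different way in \cite{mp}. We have not found Lemma \ref{key} itself in the literature.

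\section{Intersections of theta-divisors}

We recall some standard facts (see \cite{bl}). The divisor $\Theta$ is reduced and irreducible, no nonzero translation preserves it, and its Gauss map is dominant. In particular, $\theta_a$ for $a\notin\Lambda$ and $\p_V\theta$ for $V\ne0$ do not vanish identically on $\Theta$. Every section of $\OO_\Theta(\Theta)$ has the form $\p_W\theta$. Since $h^0(\OO(\Theta_a))=1$, a section of $\OO(\Theta+\Theta_a)$ which vanishes on $\Theta$ is a constant multiple of $\theta\theta_a$.

By a \emph{theta-section} we mean one of the following schemes, together with its involution:
\[
\begin{array}{lll}
Y(a,b)=\Theta_a\cap\Theta_b, & a-b\notin\Lambda, & \iota(z)=-z-a-b;\\[3pt]
Y(\p_V)=\{\theta=\p_V\theta=0\},\quad & V\neq0, & \iota(z)=-z.
\end{array}
\]
A theta-section $Y$ has pure dimension $d=g-2$ and class $[\Theta]^2$. We also regard it as the cycle $\sum m_Y(E)E$, where $m_Y(E)=m_Y(\iota E)$ is the length of $Y$ at the generic point of its component $E$.

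Let $\Omega$ be the space of holomorphic $d$-forms on $X$. An effective $d$-cycle $Z$ defines on $\Omega$ the semi-positive Hermitian form
\[
h_Z(\omega,\eta)=i^{d^2}\int_Z\omega\wedge\bar\eta .
\]
All theta-sections give the same form $h$. It is positive definite: in coordinates in which $[\Theta]$ is represented by $i\sum dz_k\wedge d\bar z_k$, the monomials $dz_I$ are orthogonal and have positive norm. Define a self-adjoint operator $P_Z\geq0$ on $(\Omega,h)$ by
\[
h_Z(\omega,\eta)=h(P_Z\,\omega,\eta).
\]
This operator is additive in $Z$, and it does not change if $Z$ is translated or reflected by $z\mapsto-z$. Its kernel consists of the forms which vanish on (the smooth part of) every component of $Z$. Thus $P_Z\ne0$ for $Z\neq0$, and $P_Y=1$ for every theta-section $Y$.

\begin{lem}\label{key}
Let a theta-section be written as $Y=Z+Z'$, where the effective cycles $Z,Z'$ are $\iota$-invariant and have no common component. Then $P_Z$ is an orthogonal projector.
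\end{lem}

\begin{proof}
We first show that the image of
\[
r:H^d(X,\OO_X)\longrightarrow H^d(Y,\OO_Y)
\]
contains the $(-1)^g$-eigenspace of $\iota$. If $Y=Y(a,b)$, we translate it so that $b=-a$. Then $\iota(z)=-z$ in both cases, and $Y$ is the zero scheme of the section $s=(\theta_a,\theta_{-a})$, respectively $s=(\theta,\p_V\theta)$, of a rank two bundle $\mathcal N$. In the first case $\mathcal N=\OO(\Theta_a)\oplus\OO(\Theta_{-a})$. In the second case $\mathcal N$ is the bundle of first jets of $\OO(\Theta)$ along $V$, an extension of $\OO(\Theta)$ by itself. Lift $\iota$ to $\mathcal N$ by
\[
(f_1(z),f_2(z))\mapsto(f_2(-z),f_1(-z)),\quad\text{respectively}\quad
(f_1(z),f_2(z))\mapsto(f_1(-z),-f_2(-z)).
\]
The lift fixes $s$, so the Koszul resolution
\[
0\to\det\mathcal N^*\to\mathcal N^*\to\mathcal I_Y\to0
\]
is equivariant. Since $\mathcal N$ is an extension of ample line bundles, $H^{g-1}(\mathcal N^*)=0$, and we obtain equivariant inclusions
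\[
\operatorname{coker}r\subset H^{g-1}(\mathcal I_Y)\subset H^g(\det\mathcal N^*).
\]
On $\det\mathcal N=\OO(2\Theta)$ the lift is $f(z)\mapsto-f(-z)$. All second order theta-functions are even, so $\iota$ acts on $H^0(\det\mathcal N)$ as $-1$. It acts on $H^g(\OO_X)$ as $(-1)^g$. By the perfect pairing $H^0(\det\mathcal N)\times H^g(\det\mathcal N^*)\to H^g(\OO_X)$, it acts on $H^g(\det\mathcal N^*)$, and hence on $\operatorname{coker}r$, as $-(-1)^g$. This proves our first claim.

Next, let $E$ run over the reduced components of $Y$. The map
\[
H^d(Y,\OO_Y)\longrightarrow\bigoplus\nolimits_E H^d(E,\OO_E)
\]
is surjective, because $H^d$ is right exact on coherent sheaves on $Y$, and the cokernel of $\OO_Y\to\bigoplus\OO_E$ has support of dimension less than $d$. Being equivariant, it is surjective on each eigenspace.

For $\omega\in\Omega$ the Dolbeault class $\bar\omega\in H^d(\OO_X)$ has eigenvalue $(-1)^d=(-1)^g$. So does the element of the direct sum which equals $\bar\omega|_E$ for $E\subset Z$ and $0$ for $E\subset Z'$. This element is therefore the image of $\bar\omega_1$ for some $\omega_1\in\Omega$. On a desingularization of $E$, an antiholomorphic form with zero Dolbeault class is zero. Hence $\omega_1=\omega$ on $Z$ and $\omega_1=0$ on $Z'$. Consequently
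\[
h(\omega_1,\cdot)=h_Z(\omega_1,\cdot)=h_Z(\omega,\cdot),
\]
that is, $\omega_1=P_Z\omega_1=P_Z\omega$. Thus $P_Z^2=P_Z$.
\end{proof}

\begin{cor}\label{orth}
Let $E$ be a component of a theta-section $Y$.

{\rm(a)} If $F$ is a component of $Y$ and $P_EP_F\ne0$, then $F=E$ or $F=\iota E$.

{\rm(b)} $m_Y(E)\cdot\#\{E,\iota E\}=\|P_E\|^{-1}$. In particular, the left side is the same for all theta-sections containing $E$.
\end{cor}

\begin{proof}
Let $Z$ be the part of $Y$ supported on $E\cup\iota E$. Then $P_Z=m_Y(E)\,\#\{E,\iota E\}\,P_E$ is a nonzero orthogonal projector, so its operator norm is $1$. This is (b). The forms in its image are killed by $P_{Z'}=1-P_Z$, so they vanish on every other component $F$. Hence $P_FP_E=0$, and (a) follows by taking adjoints.
\end{proof}

The next statement is due to Ein and Lazarsfeld \cite{el}. It also follows quickly from the lemma.

\begin{cor}\label{normal}
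$\Theta$ is normal.
\end{cor}

\begin{proof}
Otherwise the hypersurface $\Theta$ is singular along some irreducible $E$ of dimension $d$, and $E$ is a component of every $Y(\p_V)$. Take $\omega\neq0$ in the image of $P_E$. It vanishes on all components of all $Y(\p_V)$ other than $\pm E$. Near a general point $z\in\Theta$ the Gauss map is a local isomorphism, and the $Y(\p_V)$ are the preimages of the hyperplanes. So every hyperplane of $T_z\Theta$ is the tangent space of one of these components, and $\omega$ vanishes on $T_z\Theta$. But $T_z\Theta$ is a general hyperplane of $\CC^g$, whence $\omega=0$.
\end{proof}

Thus a prime divisor $E\subset\Theta$ defines a valuation $\ord_E$ of functions on $\Theta$. The multiplicities of $E$ in $Y(0,a)$ and $Y(\p_V)$ are $\ord_E\theta_a$ and $\ord_E\p_V\theta$. A meromorphic section of a line bundle on $\Theta$ with no pole along any prime divisor is regular.

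\section{Equations on the theta-divisor}

In this section and the next, $U\notin\Lambda$ and $V\ne0$ are fixed, and a prime stands for $\p_V$. For $x\in\CC^g$ and $\beta,\e\in\CC$ consider the function
\begin{equation}\label{Q}
Q=\theta\theta_x'-\theta'\theta_x+\beta\,\theta\theta_x-\e\,\theta_{-U}\theta_{x+U}.
\end{equation}
By (\ref{add}),
\begin{equation}\label{QK}
Q(z)=K(z+x/2)\cdot\bigl[K'(x/2)+\beta K(x/2)-\e K(x/2+U)\bigr].
\end{equation}
For $(x,\beta,\e)=(A-U,q,e^p)$, equation (\ref{B}) says that $Q=0$. Equation (\ref{lax}), cleared of denominators, says that $Q_U=0$. So $(A)$ and $(B)$ in Theorem \ref{semi} are equivalent.

If $x\not\equiv0,-U$, then any nontrivial relation between $K'(x/2)$, $K(x/2)$, $K(x/2+U)$ can be written as $Q=0$ with $\e\ne0$. Indeed, the relation involves $K'$, because $\theta\theta_x$ and $\theta_{-U}\theta_{x+U}$ have different divisors; and $\e=0$ would give $\theta'\theta_x=0$ on $\Theta$. Hence a trisecant of type (ii) is the same as a relation (\ref{B}), with $U=b-a$ and $A=a+b$.

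\begin{lem}\label{toC}
Condition $(B)$ of Theorem \ref{semi} implies (\ref{C}). A trisecant of type {\rm(i)} implies (\ref{C}) with $U=2a$.
\end{lem}

\begin{proof}
Put $\sigma=\theta_{x+U}$. For arbitrary $x,\beta,\e$ we have on $\Theta$
\begin{align*}
Q&=-\theta'\theta_x-\e\,\theta_{-U}\sigma,\\
Q'&=(\beta\theta'-\theta'')\theta_x-\e\,(\theta_{-U}\sigma)',\\
Q_U&=\theta_U\sigma'-\theta_U'\sigma+\beta\,\theta_U\sigma .
\end{align*}
Combining these, we get the following identity on $\Theta$:
\begin{equation}\label{id}
\theta_U\bigl[(Q'+\beta Q)\theta'-Q\theta''\bigr]+\e\,\theta_{-U}\theta'Q_U
=-\e\,\sigma\bigl[(\theta_U\theta_{-U})'\theta'-\theta_U\theta_{-U}\theta''\bigr].
\end{equation}
Under $(B)$ we have $Q=0$, $\e\ne0$, and $\sigma=\theta_A$ is not identically zero on $\Theta$. So (\ref{C}) follows.

For a flex, apply $\p_V^2+\p_W+c$ to (\ref{add}) in the variable $a$, replace $z$ by $z+a$, and restrict to $\Theta$. This gives the first of the equations
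\[
2\theta_U'\theta'=\theta_U(\theta''-\p_W\theta),\qquad
2\theta_{-U}'\theta'=\theta_{-U}(\theta''+\p_W\theta).
\]
The second follows from it by $z\mapsto-z$. Multiplying them by $\theta_{-U}$ and $\theta_U$ respectively and adding, we obtain (\ref{C}).
\end{proof}

From now until the end of Section 4 we assume (\ref{C}).

\begin{lem}\label{chain}
If $z_0\in Y(0,U)$, then $z_0+kU\in Y(\p_V)$ for some integer $k\ge0$.
\end{lem}

\begin{proof}
Suppose not, and put $z_k=z_0+kU$. If $z_{k-1},z_k\in\Theta$, then (\ref{C}) at $z_k$ reads
\[
\theta(z_{k+1})\,\theta'(z_{k-1})\,\theta'(z_k)=0.
\]
By induction, $\theta(z_k)=0$ and $\theta'(z_k)\ne0$ for all $k\geq0$. So near $(z,t)=(z_0,0)$ the function $\theta(z+kU+tV)$ is a unit times $t-t_k(z)$, where $t_k$ is holomorphic and $t_k(z_0)=0$. The germs $\delta_k=t_{k+1}-t_k$ are nonzero, since $\Theta_{kU}\neq\Theta_{(k+1)U}$.

For $k\ge1$, divide (\ref{C}) by $\theta_U\theta_{-U}\theta'$ and evaluate it at the point $z+kU+t_k(z)V$ of $\Theta$. We find that $1/\delta_k-1/\delta_{k-1}$ is holomorphic at $z_0$. Hence $\delta_k=\delta_0/(1+f\delta_0)$ with a holomorphic germ $f$ depending on $k$. The lowest Taylor term of $t_k-t_0$ at $z_0$ is therefore $k$ times that of $\delta_0$.

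On the other hand, $X$ is compact, so along some sequence $k\to\infty$ we have $kU\equiv u_k\pmod\Lambda$ with $u_k\to0$. For large $k$ in this sequence, $t_k(z)=t_0(z+u_k)$ by the uniqueness of the implicit function. Then every Taylor coefficient of $t_k-t_0$ at $z_0$ tends to zero, a contradiction.
\end{proof}

We can now deal with the invariant components.

\begin{lem}\label{inv}
Let $E\subset\Theta$ be a prime divisor invariant under the translations by $\CC V$. Then $\theta_{-U}/\theta'$, restricted to $\Theta$, has no pole along at least one of the divisors $E$ and $-E$.
\end{lem}

\begin{proof}
Every $\CC V$-invariant prime divisor of $\Theta$, and in particular $E$, is a component of $Y(\p_V)$. Since $P_{Y(0,U)}=1$, there is a component $F$ of $Y(0,U)$ with $P_EP_F\ne0$. It is not a countable union of proper subvarieties, so by Lemma \ref{chain} some translate $F+kU$ lies in $Y(\p_V)$. By Corollary \ref{orth}(a), $F+kU=\pm E$.

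It follows that $F$ and $-F-U$ are $\CC V$-invariant. Both lie in $\Theta$, so both are components of $Y(\p_V)$. Applying Corollary \ref{orth}(a) again, we get
\[
\{F,\,-F-U\}\subset\{E,-E\}=\{F,-F\}.
\]
Corollary \ref{orth}(b), applied to $F$ in $Y(0,U)$ and in $Y(\p_V)$, now gives $\ord_F\theta_U\ge\ord_F\theta'$. After the substitution $z\mapsto-z$ this becomes $\ord_{-F}\theta_{-U}\geq\ord_{-F}\theta'$.
\end{proof}

\section{The curve of trisecants}

We now treat $\e$ as a formal variable.

\begin{lem}\label{formal}
There are formal series $x(\e)\in\e\,\CC^g[[\e]]$ and $\beta(\e)\in\e\,\CC[[\e]]$, with $x(\e)\ne0$, for which $Q=0$.
\end{lem}

\begin{proof}
Suppose that $x,\beta$ have no constant terms and $Q=\e^sR+O(\e^{s+1})$. For $s=1$ this holds with $x=0$, $\beta=0$. We shall remove $R$ by changing the coefficients of $\e^s$ in $x$ and $\beta$.

By (\ref{QK}), $R$ is a section of $\OO(2\Theta)$; in particular, it is even. The right side of (\ref{id}) is zero by (\ref{C}), and the coefficient of $\e^s$ on the left side gives
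\begin{equation}\label{R}
R'\theta'=R\,\theta''\quad\text{on }\Theta .
\end{equation}
We claim that $R/\theta'$ is regular on $\Theta$. Let $E$ be a component of $Y(\p_V)$, and put $m=\ord_E\theta'$.

Assume first that $E$ is $\CC V$-invariant. On $\Theta$ every coefficient of $Q=-\theta'\theta_x-\e\theta_{-U}\theta_{x+U}$ belongs to the ideal generated by $\theta'$ and $\theta_{-U}$. By Lemma \ref{inv}, $R/\theta'$ has no pole along one of $\pm E$. Being odd, it has no pole along either.

Assume now that $E$ is not invariant. Near a general point of $E$ choose a function $y$ such that $\theta$ and $y$ generate the ideal of $E$. Since $\theta'=0$ on $E$ and $V$ is not tangent to $E$, we have $y'\ne0$ at this point. A holomorphic function $f$ with $\ord_Ef=k\le m$ has there the form $y^ku+\theta v$, where $u$ is a unit. On $\Theta$ we get $f'=ky^{k-1}y'u+y^ku'+\theta'v$, so $f'/f-ky'/y$ is regular. If $k=\ord_ER<m$, we apply this to $f=R$ and to $f=\theta'$. Then (\ref{R}) shows that $(m-k)y'/y$ is regular, which is false. This proves the claim.

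Thus $R/\theta'$ is a section of $\OO_\Theta(\Theta)$, and $R=\theta'\p_W\theta$ on $\Theta$ for some vector $W$. The section $R+\theta\,\p_W\theta'-\theta'\p_W\theta$ of $\OO(2\Theta)$ vanishes on $\Theta$, so for some constant $c$
\[
R+\theta\,\p_W\theta'-\theta'\p_W\theta+c\,\theta^2=0 .
\]
The left side is the coefficient of $\e^s$ in $Q$ after $x$ and $\beta$ are replaced by $x+\e^sW$ and $\beta+\e^sc$. This completes the induction. At the first step $R=-\theta_U\theta_{-U}$ does not vanish identically on $\Theta$, so $W\neq0$, and $x(\e)\ne0$.
\end{proof}

Consider the analytic set
\[
\Gamma=\{x\in\CC^g:\ K'(x/2)\wedge K(x/2)\wedge K(x/2+U)=0\}.
\]
By (\ref{QK}), its equations vanish on the nonzero formal arc $x(\e)$. So the ideal which they generate at $0$ contains no power of the maximal ideal, and $\Gamma$ has positive dimension at $0$. As we saw in Section 3, every $x\in\Gamma$ with $x\not\equiv0,-U$ yields a relation $Q=0$ with $\e\in\CC^*$. Hence $(C)$ implies $(B)$.

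Let $x,y$ be two such points, and let $\e_1,\e_2$ be the corresponding values of $\e$. On $\Theta$ we have $\theta'\theta_x=-\e_1\theta_{-U}\theta_{x+U}$ and $\theta'\theta_y=-\e_2\theta_{-U}\theta_{y+U}$. So $\e_2\theta_x\theta_{y+U}-\e_1\theta_y\theta_{x+U}$ vanishes on $\Theta$, and for some constant $\gamma$
\begin{equation}\label{fam}
\e_2\,\theta_x\theta_{y+U}-\e_1\,\theta_y\theta_{x+U}=\gamma\,\theta\,\theta_{x+y+U}.
\end{equation}
By (\ref{add}), the vectors
\[
K\Bigl(\frac x2-\frac{y+U}2\Bigr),\qquad K\Bigl(\frac x2-\frac{y-U}2\Bigr),\qquad K\Bigl(\frac x2+\frac{y+U}2\Bigr)
\]
are linearly dependent. The differences $U$, $y$, $y+U$ of their arguments are nonzero in $X$. Fixing $y$ and letting $x$ vary, we conclude from the Gunning--Welters criterion that $X$ is a Jacobian. Together with Lemma \ref{toC}, this proves Theorem \ref{semi}, and Theorem \ref{main} for types (i) and (ii).

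\section{Three distinct points}

Equations (\ref{laxd}) and (\ref{Bd}) are both equivalent to
\begin{equation}\label{tri}
e^q\,\theta_{A+V}\theta_U=e^p\,\theta_{A+U}\theta_V+\theta_A\theta_{U+V},
\end{equation}
the first by clearing denominators and the second by (\ref{add}). In a relation of type (iii) no coefficient is zero, since the products $\theta_{a_i}\theta_{-a_i}$ have different divisors. So such a relation is the same as (\ref{Bd}), with $U=a_2-a_1$, $V=a_3-a_1$, $A=a_2+a_3$.

For three distinct points $a_1,a_2,a_3\in X$, let $T$ be the sum of the $d$-dimensional components of $\Theta_{a_1}\cap\Theta_{a_2}\cap\Theta_{a_3}$. We call the triple \emph{nondegenerate} if no nonzero form in $\Omega$ vanishes on $T$, that is, if $P_T$ is invertible. The operator $P_T$ does not change when the triple is translated or replaced by its negative.

\begin{lem}\label{nondeg}
The points $a_1,a_2,a_3$ of a trisecant of type {\rm(iii)} form a nondegenerate triple.
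\end{lem}

\begin{proof}
Let $\omega\in\Omega$ vanish on $T$. Denote by $[a,b]$ the cycle obtained from $Y(a,b)$ by deleting the components on which $\omega$ vanishes. Let $\{i,j,k\}=\{1,2,3\}$. Restricting to $\Theta_{a_i}$ the linear relation between the three products $\theta_{a_l}\theta_{-a_l}$, we get
\[
[a_i,a_j]+[a_i,-a_j]=[a_i,a_k]+[a_i,-a_k].
\]
By the choice of $\omega$, the cycles $[a_i,a_j]$ and $[a_i,a_k]$ have no common component. Hence $[a_i,a_j]\le[a_i,-a_k]$. The number $h_Z(\omega,\omega)$ equals $h(\omega,\omega)$ when $Z$ is either side of this inequality, and it is positive for each of their components. So $[a_i,a_j]=[a_i,-a_k]$.

It follows that $z\mapsto-z$ carries $[a_2,a_3]=[a_2,-a_1]$ to $[a_1,-a_2]=[a_1,a_3]$. Exchanging the indices $2$ and $3$, we see that it also carries $[a_2,a_3]$ to $[a_1,a_2]$. The cycles $[a_1,a_2]$ and $[a_1,a_3]$ are thus equal and have no common component. So they are zero, $h(\omega,\omega)=0$, and $\omega=0$.
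\end{proof}

\begin{lem}\label{tangent}
If the triple $\{0,U,V\}$ is nondegenerate, then $X$ is a Jacobian, and condition $(B)$ of Theorem \ref{disc} holds.
\end{lem}

\begin{proof}
Put $S=U-V$, and let $T$ be the cycle of the translated triple $\{0,-U,-S\}$. We claim that the meromorphic section
\[
\rho=\theta_{-S}\,\theta_{-V}/\theta_{-U}
\]
of $\OO_\Theta(\Theta)$ is regular. Let $E$ be a component of $Y(0,-U)$. The involution $\iota(z)=U-z$ of this theta-section exchanges $\Theta_{-S}$ and $\Theta_{-V}$. Since $P_EP_T\ne0$, Corollary \ref{orth}(a) shows that $E$ or $\iota E$ is a component of $T$. So at least one of $\theta_{-S},\theta_{-V}$ vanishes on $E$, and both vanish if $\iota E=E$.

Put $\mu=\|P_E\|^{-1}$. By Corollary \ref{orth}(b), each of these two factors which vanishes on $E$ has order at least $\mu/2$. The order of $\theta_{-U}$ is $\mu/2$ if $\iota E\neq E$, and $\mu$ if $\iota E=E$. In both cases $\ord_E\rho\geq0$, as claimed.

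Hence $\rho=\p_W\theta$ with $W\ne0$. The section $\theta\,\p_W\theta_{-U}-\theta_{-U}\p_W\theta+\theta_{-S}\theta_{-V}$ vanishes on $\Theta$, so it is a multiple of $\theta\theta_{-U}$. This is a relation $Q=0$ for the pair $(S,W)$ in place of $(U,V)$, with $x=-U$ and $\e=-1$. As $-U\not\equiv0,-S$, Theorem \ref{semi} applies, and $X$ is a Jacobian.

Finally, write (\ref{fam}) for the pair $(S,W)$, taking $y=-U$ and a point $x=A-U$ of $\Gamma$ with $A\not\equiv0,U,V$. Its translate by $U+V$ is a nontrivial relation between the three products in (\ref{tri}). Their divisors are different, so all its coefficients are nonzero.
\end{proof}

Lemmas \ref{nondeg} and \ref{tangent} complete the proof of Theorem \ref{main}, and of the assertions of Theorem \ref{disc} about $(A)$ and $(B)$.

\bigskip\noindent
{\bf The cubic equation.} It remains to compare $(B)$ with $(C)$ in Theorem \ref{disc}. Translating (\ref{tri}) by $-U$, $-V$, $-U-V$ and restricting to $\Theta$, we get
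\[
e^p\theta_A\theta_{V-U}=-\theta_{A-U}\theta_V,\qquad
e^q\theta_A\theta_{U-V}=\theta_{A-V}\theta_U,\qquad
e^q\theta_{A-U}\theta_{-V}=e^p\theta_{A-V}\theta_{-U}.
\]
Elimination of $\theta_{A-U}$ and $\theta_{A-V}$ gives (\ref{Cd}). The converse follows from Lemma \ref{tangent} and our last lemma.

\begin{lem}
Suppose that (\ref{Cd}) holds, and that the subgroup of $X$ generated by $U,V$ is not of the form $(\ZZ/N)^2$, $N\geq2$. Then the triple $\{0,U,V\}$ is nondegenerate.
\end{lem}

\begin{proof}
Let $T$ be the cycle of this triple, and let $\Pi$ be the orthogonal projector onto $\ker P_T$. We must show that $\Pi=0$. Put $c_1=U$, $c_2=-V$, $c_3=V-U$. Then $c_1+c_2+c_3=0$, and (\ref{Cd}) reads
\begin{equation}\label{ccc}
\theta_{c_1}\theta_{c_2}\theta_{c_3}=-\theta_{-c_1}\theta_{-c_2}\theta_{-c_3}\quad\text{on }\Theta.
\end{equation}
For $i\ne j$ the triple $\{0,c_i,-c_j\}$ is a translate of $\pm\{0,U,V\}$, so its cycle $T_{ij}$ has $P_{T_{ij}}=P_T$. Let $Z_i$ be the part of $Y(0,c_i)$ formed by the components $E$ with $P_EP_T=0$. By Corollary \ref{orth}(a), for either $j\neq i$ the remaining components are exactly those of $T_{ij}$ and $\iota T_{ij}$. Hence $\ker(1-P_{Z_i})=\ker P_T$, and Lemma \ref{key} gives $P_{Z_i}=\Pi$.

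A component $E$ of $Z_i$ does not lie in $\Theta_{-c_j}$ for $j\ne i$. By (\ref{ccc}) it lies in $\Theta_{-c_i}$. This has two consequences. First, $Z_i$ and $Z_j$ have no common component. Second, $-E$ lies in $Y(0,c_i)$, and therefore in $Z_i$. So the support of $Z_i$ is preserved by $z\mapsto-z$ as well as by $z\mapsto-z-c_i$, and hence by the translation by $c_i$.

It is now enough to find $i\ne j$ and a theta-section which contains the supports of $Z_i$ and $Z_j$, and whose involution preserves each of them. Corollary \ref{orth}(a) will then give $\Pi=P_{Z_i}P_{Z_j}=0$.

Suppose that some $c_i$ has infinite order in $X$. Then the closure of $\ZZ c_i$ has positive dimension, so the components of $Z_i$ are $\CC W$-invariant for some $W\neq0$. A $d$-dimensional subvariety is $\CC W$-invariant if and only if the contractions with $W$ of all holomorphic $(d+1)$-forms on $X$ vanish on it. Since $\ker P_{Z_j}=\ker P_{Z_i}$, the components of $Z_j$ are invariant too, and we take $Y(\p_W)$.

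If two of the subgroups $\ZZ c_i,\ZZ c_j\subset X$ have a common element $c\ne0$, we take $Y(0,c)$.

In the remaining case the group generated by $U,V$ is the direct sum of any two of the three finite cyclic groups $\ZZ c_i$. These then have the same order $N$, and the group is $(\ZZ/N)^2$, contrary to the hypothesis.
\end{proof}

\end{document}
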